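\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Sharp Gaussian comparison inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare two Gaussian measures with arbitrary covariances on products of symmetric convex sets. We prove the sharp inequality
$$\gamma_\Sigma(K_1\times\cdots\times K_I)\le \max_{E=E_1\oplus\cdots\oplus E_I}\Big[\frac{\det\Gamma_E}{\det\Sigma_E}\Big]^{1/2}\gamma_\Gamma(K_1\times\cdots\times K_I)$$
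and determine its equality cases. In particular, every symmetric box is at least as likely under $\gamma_\Gamma$ as under $\gamma_\Sigma$ if and only if every principal minor of $\Gamma$ is at most the corresponding minor of $\Sigma$. This is the exact two-sided form of Slepian's inequality. It contains the Gaussian correlation inequality, and its proof is an elementary maximum principle. As a geometric consequence, the volume of the polar of $\mathrm{conv}(\pm u_1,\cdots,\pm u_n)\subset\R^d$ is a non-increasing function of the absolute values of the $d\times d$ determinants of the $u_i$. Finally, we treat Gaussian vectors with non-zero means and convex sets with arbitrary barycenters.
\end{abstract}
\maketitle

\section{Introduction}

Slepian's inequality \cite{Slepian} says that two centered Gaussian vectors $X,Y$ in $\R^n$ with the same variances satisfy
$$\P(X_i\le t_i\ \forall i)\le \P(Y_i\le t_i\ \forall i)\quad\forall t\in\R^n$$
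exactly when $\E X_iX_j\le \E Y_iY_j$ for all $i,j$. Norms, small balls and confidence regions lead instead to the two-sided inequality
\begin{equation}\label{eq:twosided}
\P(|X_i|\le t_i\ \forall i)\le \P(|Y_i|\le t_i\ \forall i)\quad\forall t\in(0,\infty)^n,
\end{equation}
for which no entrywise criterion is valid \cite{Sidak68}. Let $\Sigma$ and $\Gamma$ be the covariances of $X$ and $Y$. Then \eqref{eq:twosided} is known if $\Gamma\le\Sigma$ (Anderson \cite{Anderson}) and if $\Sigma$ is the diagonal part of $\Gamma$ (Khatri \cite{Khatri}, \v{S}id\'ak \cite{Sidak67}). Further sufficient conditions can be found in \cite{Sidak68,DEOPSS,Bolviken}. The case where $\Sigma$ is a block diagonal part of $\Gamma$ is the Gaussian correlation inequality
$$\gamma_n(K\cap L)\ge\gamma_n(K)\gamma_n(L)\quad\text{for symmetric convex }K,L\subset\R^n,$$
which was open for decades until Royen proved it \cite{Royen,LM}. This leaves two questions.
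\begin{itemize}
\item[(i)] For which pairs $(\Sigma,\Gamma)$ does \eqref{eq:twosided} hold?
\item[(ii)] For an arbitrary pair, what is the best constant in \eqref{eq:twosided}, and in its analogue for symmetric convex sets in place of intervals?
\end{itemize}

Two methods give partial answers. Royen differentiates a Laplace transform along a path of covariances. His computation gives \eqref{eq:twosided} whenever $\Sigma$ can be joined to $\Gamma$ by a smooth path along which all principal minors are non-increasing. Such a path need not exist, even if the minors at its endpoints are ordered (see Remark \ref{rem:nopath}).

The second method is the Gaussian saturation principle of Nakamura and Tsuji \cite{NT1}. Milman \cite{Milman} showed that it implies Royen's theorem, and it was extended to centered sets in \cite{NT2} and to a Forward-Reverse Brascamp-Lieb inequality in \cite{MNT1}. From the latter, Milman, Nakamura and Tsuji \cite{MNT2} (for two sets) and Ammari \cite{Ammari} (for any number) derived the sharp inequality
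\begin{equation}\label{eq:ammari}
\prod_{i}\gamma_{\Sigma_i}(K_i)^{\lambda_i}\le\max_{E}\Big[\frac{\det\Gamma_E}{\prod_i\det((\Sigma_i)_E)^{\lambda_i}}\Big]^{1/2}\gamma_\Gamma\Big(\sum_i\lambda_iK_i\Big)
\end{equation}
for centered convex sets and positive weights $\lambda_i$ of sum one, where $E$ runs over all subspaces. In all of these results the smaller side is a product of separate integrals. The proofs iterate a self-convolution, which preserves product functions only when the measure is itself a product. They therefore apply to (i) and (ii) only when $X$ has independent components.

In this paper, we answer both questions in full. As in \eqref{eq:ammari}, the sharp constant is a maximal ratio of determinants. We also characterize equality, and we study what remains true for non-zero means and for non-symmetric sets.

Our starting point is the classical rotation of two independent copies by $45$ degrees. It was used by Brascamp and Lieb \cite{BL}, Lieb \cite{Lieb} and Carlen \cite{Carlen}, and for the correlation problem in \cite{SSZ,Milman,NT2}. That the slices of an extremizer are again extremal is an idea from \cite{Lieb,Carlen}. What we add is to exchange $X$ for $Y$ in one copy at a time, so that no convolution is ever formed, and to use the slices as a maximum principle. To our knowledge, the resulting theorems are new when $\Sigma$ is not block diagonal, apart from what monotone paths provide.

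\subsection{Gaussian comparison, convexity and symmetry}
Fix a decomposition $\R^n=\R^{n_1}\oplus\cdots\oplus\R^{n_I}$. Let $\K$ be the family of products $K=K_1\times\cdots\times K_I$ of closed convex sets $K_i=-K_i\subset\R^{n_i}$. A subspace is \emph{split} if it has the form $E=E_1\oplus\cdots\oplus E_I$ with $E_i\subset\R^{n_i}$. For $\Gamma\in\Sym_{\ge0}(n)$, we write $\gamma_\Gamma$ for the centered, possibly degenerate, Gaussian measure with covariance $\Gamma$. We set $\Gamma_E=P_E\Gamma|_E$, and $\Gamma_J=(\Gamma_{ij})_{i,j\in J}$ for $J\subset\{1,\cdots,n\}$. Empty determinants are equal to $1$.

\begin{theorem}\label{thm:main}
Let $\Sigma\in\Sym_{>0}(n)$ and $\Gamma\in\Sym_{\ge0}(n)$. Then, for every $K\in\K$,
\begin{equation}\label{eq:main}
\gamma_\Sigma(K)\le C(\Sigma,\Gamma)\,\gamma_\Gamma(K),\qquad C(\Sigma,\Gamma):=\max_{E\text{ split}}\Big[\frac{\det\Gamma_E}{\det\Sigma_E}\Big]^{1/2},
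\end{equation}
and no smaller constant is possible.
\end{theorem}

Note that $C(\Sigma,\Gamma)\ge1$, because $\{0\}$ is split. The core of the theorem is the case of intervals, which answers (i) when $C=1$.

\begin{theorem}\label{thm:box}
Let $X,Y$ be centered Gaussian vectors with covariances $\Sigma,\Gamma\in\Sym_{\ge0}(n)$, and let $C>0$. Then
$$\P(|X_i|\le t_i\ \forall i)\le C\,\P(|Y_i|\le t_i\ \forall i)\quad\forall t\in(0,\infty)^n$$
if and only if $\det\Gamma_J\le C^2\det\Sigma_J$ for every $J\subset\{1,\cdots,n\}$.
\end{theorem}

\begin{remark}\label{rem:nopath}
Let $n\ge3$ and $0<\rho<\frac1{n-1}$. Let $\Sigma$ and $\Gamma$ have unit diagonal, with all other entries equal to $\rho$ and to $-\rho$ respectively. For $|J|=k+1$,
$$\det\Gamma_J=(1+\rho)^k(1-k\rho)\le(1-\rho)^k(1+k\rho)=\det\Sigma_J,$$
since $\operatorname{artanh}(k\rho)\ge k\operatorname{artanh}\rho$. Hence \eqref{eq:twosided} holds. However, the minors of size one and two agree. A path with monotone minors would keep the absolute value of every entry fixed, so it could not lead from $\Sigma$ to $\Gamma$.
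\end{remark}

By Theorem \ref{thm:main}, determinant inequalities become inequalities between probabilities. Oppenheim's inequality gives the following.

\begin{corollary}\label{cor:schur}
Write $\Gamma\in\Sym_{\ge0}(n)$ in blocks $(\Gamma_{ij})_{1\le i,j\le I}$. Let $R\in\Sym_{\ge0}(I)$ have unit diagonal, and set $\Sigma=(R_{ij}\Gamma_{ij})_{i,j}$. Then $\gamma_\Sigma(K)\le\gamma_\Gamma(K)$ for every $K\in\K$.
\end{corollary}

When $R$ is the identity, this is the Gaussian correlation inequality. For the Lebesgue measure we obtain a statement in the spirit of the Kneser-Poulsen problem, with determinants in place of distances.

\begin{corollary}\label{cor:polytope}
Let $u_1,\cdots,u_n$ and $v_1,\cdots,v_n$ be two spanning families in $\R^d$ such that
$$|\det(v_i)_{i\in B}|\le|\det(u_i)_{i\in B}|\quad\text{whenever }|B|=d.$$
Then
$$\big|\{z\in\R^d:|\langle u_i,z\rangle|\le1\ \forall i\}\big|\le\big|\{z\in\R^d:|\langle v_i,z\rangle|\le1\ \forall i\}\big|.$$
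\end{corollary}

The case $d=2$ follows from an inequality of Burago and Ivanov \cite{BI}, and the case $n=d+1$ from Busemann's convexity theorem \cite{Busemann}.

Non-zero means contribute one further term. Write $|x|_\Sigma^2=\langle\Sigma^{-1}x,x\rangle$ and, for $A\in\Sym_{\ge0}(n)$,
$$q_\Sigma(A,\alpha)=\min_{x\in\R^n}\big(|x-\alpha|_\Sigma^2+\langle Ax,x\rangle\big)=\langle A(I_n+\Sigma A)^{-1}\alpha,\alpha\rangle .$$

\begin{theorem}\label{thm:means}
Let $\Sigma,\Gamma\in\Sym_{>0}(n)$ and $\alpha,\beta\in\R^n$, and set
$$\Delta=\sup_{A=\mathrm{diag}(A_1,\cdots,A_I)\ge0}\big(q_\Gamma(A,\beta)-q_\Sigma(A,\alpha)\big)\in\big[0,|\beta|_\Gamma^2\big].$$
Then
\begin{equation}\label{eq:means}
\gamma_\Sigma(K-s\alpha)\le C(\Sigma,\Gamma)\,e^{s^2\Delta/2}\,\gamma_\Gamma(K-s\beta)\quad\forall K\in\K,\ s\in\R.
\end{equation}
Conversely, if \eqref{eq:means} holds with constants $C',\Delta'$, then $C'\ge C(\Sigma,\Gamma)$ and $\Delta'\ge\Delta$.
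\end{theorem}

In contrast with \eqref{eq:ammari} and with the correlation inequality, symmetry cannot be replaced by centering in Theorem \ref{thm:main} (Proposition \ref{prop:counter}). Its infinitesimal form does extend to all convex sets (Theorem \ref{thm:bary}).

\subsection{Structure of the paper}
Section 2 contains the maximum principle and the proofs of Theorems \ref{thm:box} and \ref{thm:main}. In Section 3, we determine the equality cases and prove the two corollaries. Section 4 deals with means and with barycenters. Throughout, $X,X'\sim\gamma_\Sigma$ and $Y,Y'\sim\gamma_\Gamma$ denote independent random vectors.

\section{Proof of Theorem \ref{thm:main}}

In this section, $|x|=(|x_1|,\cdots,|x_n|)$ and inequalities between vectors are coordinatewise. Put $F_\Sigma(t)=\P(|X|\le t)$. If $\Sigma>0$, this function is continuous on $\R^n$ and vanishes outside $(0,\infty)^n$.

\begin{lemma}[Maximum principle]\label{lem:max}
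Let $\Sigma,\Gamma\in\Sym_{>0}(n)$. If $F_\Sigma/F_\Gamma$ attains its supremum $M$ over $(0,\infty)^n$ at a point $t$, then $F_\Sigma/F_\Gamma=M$ on $\prod_i(0,\sqrt2t_i)$.
\end{lemma}

\begin{proof}
The vectors $(X\pm X')/\sqrt2$ are independent with law $\gamma_\Sigma$, and $\max(|a+b|,|a-b|)=|a|+|b|$ for real $a,b$. Hence
$$F_\Sigma(t)^2=\P(|X|+|X'|\le\sqrt2t),$$
and likewise for $\Gamma$. If either vector is fixed, this event says that the other one lies in a symmetric box. We apply $F_\Sigma\le MF_\Gamma$ first conditionally on $X$ and then conditionally on $Y'$:
\begin{align*}
F_\Sigma(t)^2=\P(|X|+|X'|\le\sqrt2t)&\le M\,\P(|X|+|Y'|\le\sqrt2t)\\
&\le M^2\,\P(|Y|+|Y'|\le\sqrt2t)=M^2F_\Gamma(t)^2 .
\end{align*}
The two ends agree by assumption. So the first inequality is an equality, which means that
$$F_\Sigma(\sqrt2t-|X|)=MF_\Gamma(\sqrt2t-|X|)\quad\text{almost surely.}$$
Since $|X|$ has a positive density on $(0,\infty)^n$, the claim follows by continuity.
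\end{proof}

To produce a maximum point, we compactify the orthant.

\begin{lemma}\label{lem:boundary}
Let $\Sigma,\Gamma\in\Sym_{>0}(n)$. The ratio $F_\Sigma/F_\Gamma$ extends to a continuous function $\Phi$ on $[0,\infty]^n$. If $J=\{i:t_i=0\}$ and $S=\{i:0<t_i<\infty\}$, then
\begin{equation}\label{eq:face}
\Phi(t)=\Big[\frac{\det\Gamma_J}{\det\Sigma_J}\Big]^{1/2}\frac{F_{\Sigma'}(t_S)}{F_{\Gamma'}(t_S)} .
\end{equation}
Here $\Sigma'>0$ is the covariance of $X_S$ given $X_J=0$, the matrix $\Gamma'>0$ is defined in the same way from $Y$, and the last quotient is $1$ if $S=\emptyset$.
\end{lemma}

\begin{proof}
Let $\varphi_\Sigma$ be the density of $\gamma_\Sigma$. For $s\in(0,\infty)^n$, the substitution $x_j=s_jw_j$, $j\in J$, gives
$$\frac{F_\Sigma(s)}{\prod_{j\in J}s_j}=\int_{[-1,1]^J}\int_{\{|x_i|\le s_i\ \forall i\notin J\}}\varphi_\Sigma\big((s_jw_j)_{j\in J},x\big)\,dx\,dw .$$
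The integrand is bounded by a fixed Gaussian function of $x$. By dominated convergence, as $s\to t$ the right-hand side tends to
$$2^{|J|}\int_{\{|x_i|\le t_i\ \forall i\notin J\}}\varphi_\Sigma(0_J,x)\,dx=\Big(\frac2\pi\Big)^{|J|/2}\frac{F_{\Sigma'}(t_S)}{\sqrt{\det\Sigma_J}}\in(0,\infty).$$
The same holds for $\Gamma$. Thus $F_\Sigma/F_\Gamma$ has the limit \eqref{eq:face} at every point of $[0,\infty]^n$. As $(0,\infty)^n$ is dense, these limits form a continuous function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:box}]
For any $\Sigma\ge0$ and any $J$,
\begin{equation}\label{eq:small}
\lim_{\epsilon\downarrow0}\epsilon^{-|J|}\,\P(|X_j|\le\epsilon\ \forall j\in J)=\Big(\frac2\pi\Big)^{|J|/2}(\det\Sigma_J)^{-1/2}\in(0,\infty].
\end{equation}
Letting $t_i\to\infty$ for $i\notin J$ and then using \eqref{eq:small} shows that the condition on the minors is necessary.

For sufficiency, assume first that $\Sigma,\Gamma>0$. Let $t$ maximize $\Phi$ on the compact space $[0,\infty]^n$, and let $J,S$ be as in Lemma \ref{lem:boundary}. If $S\ne\emptyset$, then $t_S$ maximizes $F_{\Sigma'}/F_{\Gamma'}$ over $(0,\infty)^S$, by \eqref{eq:face}. Lemma \ref{lem:max} shows that $\Phi$ keeps its value when $t_S$ is replaced by $\epsilon t_S$ with $0<\epsilon<1$. By continuity, this remains true for $\epsilon=0$. In all cases, $\Phi$ is therefore maximal at a point of $\{0,\infty\}^n$, and \eqref{eq:face} gives
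$$\max\Phi=\max_J\Big[\frac{\det\Gamma_J}{\det\Sigma_J}\Big]^{1/2}\le C .$$

In general, the identity $\det(\Sigma+\epsilon I_n)_J=\sum_{J'\subset J}\epsilon^{|J\setminus J'|}\det\Sigma_{J'}$ shows that $\Sigma+\epsilon I_n$ and $\Gamma+\epsilon I_n$ satisfy the hypothesis with the same $C$. We may let $\epsilon\downarrow0$, because $\P(|X_i|=t_i)=\P(|Y_i|=t_i)=0$ for $t_i>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove slightly more: for $\Sigma,\Gamma\in\Sym_{\ge0}(n)$ and $C>0$,
\begin{equation}\label{eq:degenerate}
\det\Gamma_E\le C^2\det\Sigma_E\ \text{ for all split }E\quad\Longrightarrow\quad\gamma_\Sigma(K)\le C\gamma_\Gamma(K)\ \text{ for all }K\in\K.
\end{equation}
A non-empty $K\in\K$ is a countable intersection of slabs $\{|\langle u_k,x\rangle|\le t_k\}$, where $t_k>0$ and each $u_k$ belongs to one of the blocks $\R^{n_i}$. By monotone convergence, it suffices to treat finitely many slabs.

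We apply Theorem \ref{thm:box} to $(\langle u_k,X\rangle)_k$ and $(\langle u_k,Y\rangle)_k$. If $(u_k)_{k\in J}$ is linearly dependent, both minors indexed by $J$ vanish. Otherwise these vectors form a basis of a split subspace $E$, and
$$\det(\langle\Sigma u_k,u_l\rangle)_{k,l\in J}=\det(\langle u_k,u_l\rangle)_{k,l\in J}\cdot\det\Sigma_E,$$
with the same formula for $\Gamma$. This proves \eqref{eq:degenerate}.

For sharpness, take a maximizing split subspace $E$, and let $(u_k)$ be a union of orthonormal bases of the $E_i$. By \eqref{eq:small}, the sets $K=\{|\langle u_k,x\rangle|\le\epsilon\ \forall k\}$ satisfy $\gamma_\Sigma(K)/\gamma_\Gamma(K)\to C(\Sigma,\Gamma)$ as $\epsilon\downarrow0$.
\end{proof}

\section{Equality cases and determinant inequalities}

\subsection{Slices of convex sets and equality cases}
For a closed convex set $K\subset\R^n$ and $x\in\R^n$, define the slice
$$K^x=\Big\{y:\frac{x+y}{\sqrt2}\in K\text{ and }\frac{x-y}{\sqrt2}\in K\Big\}=(\sqrt2K-x)\cap(x-\sqrt2K).$$
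It has the following properties.
\begin{itemize}
\item[(a)] $K^x$ is closed, convex and symmetric. It contains $0$ in its interior if $x\in\mathrm{int}(\sqrt2K)$.
\item[(b)] If $K=\prod_iK_i$, then $K^x=\prod_iK_i^{x_i}\in\K$.
\item[(c)] If $K=-K$, then $y\in K^x$ if and only if $x\in K^y$. Moreover, $K^x\subset K^0=\sqrt2K$.
\end{itemize}

\begin{theorem}\label{thm:equality}
In the setting of Theorem \ref{thm:main}, let $K\in\K$ have non-empty interior. Let $E_i$ be the orthogonal complement in $\R^{n_i}$ of the largest subspace contained in $K_i$, and set $E=\bigoplus_iE_i$. Then equality holds in \eqref{eq:main} if and only if $C(\Sigma,\Gamma)=1$ and
$$\Gamma_E=D\Sigma_ED\quad\text{for some }D=\epsilon_1\mathrm{Id}_{E_1}\oplus\cdots\oplus\epsilon_I\mathrm{Id}_{E_I},\quad\epsilon_i\in\{-1,1\}.$$
\end{theorem}

\begin{proof}
The condition is sufficient, since $K=(K\cap E)+E^\perp$ and $D$ preserves $K\cap E$. For the converse, write $C=C(\Sigma,\Gamma)$. Call $L\in\K$ \emph{extremal} if it has non-empty interior and $\gamma_\Sigma(L)=C\gamma_\Gamma(L)$.

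We first show that slices of extremal sets are extremal. By \eqref{eq:main}, (b) and (c),
$$\gamma_\Sigma(L)^2=\P(X'\in L^X)\le C\,\P(Y'\in L^X)=C\,\P(X\in L^{Y'})\le C^2\,\P(Y\in L^{Y'})=C^2\gamma_\Gamma(L)^2 .$$
If $L$ is extremal, then $\gamma_\Sigma(L^x)=C\gamma_\Gamma(L^x)$ for almost every $x$. Both sides are continuous at each $x\in\mathrm{int}(\sqrt2L)$. Indeed, as $x'\to x$, the indicator of $L^{x'}$ converges to that of $L^x$ off $\partial L^x$. This boundary meets each ray from $0$ at most once and avoids $0$, so it is null for every centered Gaussian measure. Hence $L^x$ is extremal for all $x\in\mathrm{int}(\sqrt2L)$. In particular, so is $\sqrt2L$.

Now let $K$ be extremal. Then so is $2^{k/2}K$ for every $k\ge0$, and letting $k\to\infty$ gives $C=1$. Let $S_0=\{i:E_i\neq\{0\}\}$. For $i\in S_0$, let $N_i$ be the set of outer unit normals at the boundary points of $K_i$ which have a unique supporting hyperplane. The set $N_i$ spans $E_i$. To see this, note that the gauge of $K_i\cap E_i$ is a norm on $E_i$ whose gradient is almost everywhere a multiple of an element of $N_i$. This norm would vanish on any vector of $E_i$ orthogonal to $N_i$.

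Fix $S\subset S_0$, $t>0$ and, for $i\in S$, a normal $u_i\in N_i$ with a corresponding point $p_i\in\partial(\sqrt2K_i)$. Put $x_i=p_i-2^{-k/2}tu_i$ for $i\in S$, and $x_i=0$ otherwise. For large $k$, we have $x\in\mathrm{int}(\sqrt2K)$, so $2^{k/2}K^x$ is extremal. Its factor of index $i\in S$ is $H_k\cap(-H_k)$, where
$$H_k=2^{k/2}(\sqrt2K_i-p_i)+tu_i$$
increases to the half-space $\{\langle u_i,y\rangle\le t\}$, up to boundary points. The other factors increase to the whole blocks. Thus $\{y:|\langle u_i,y\rangle|\le t\ \forall i\in S\}$ is extremal. Letting $t\downarrow0$ and using \eqref{eq:small}, we find that
$$\delta_S(u):=\det(\langle\Sigma u_i,u_j\rangle)_{i,j\in S}-\det(\langle\Gamma u_i,u_j\rangle)_{i,j\in S}$$
vanishes on $\prod_{i\in S}N_i$. Now $\delta_S$ is a quadratic form in each $u_i\in\R^{n_i}$, and it is non-negative because $C=1$. The zeros of a non-negative quadratic form make up a subspace. Arguing one variable at a time, we get $\delta_S=0$ on $\prod_{i\in S}E_i$.

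Hence, for any non-zero $u_i\in E_i$, the covariances of $\xi=(\langle u_i,X\rangle)_{i\in S_0}$ and $\eta=(\langle u_i,Y\rangle)_{i\in S_0}$ have the same principal minors. In particular, both are non-degenerate. These minors determine the Laplace transform
$$\E e^{-\frac12\sum_i\lambda_i\xi_i^2}=\det\big(\mathrm{Id}+\mathrm{Cov}(\xi)\,\mathrm{diag}(\lambda)\big)^{-1/2},$$
so $(|\xi_i|)_i$ and $(|\eta_i|)_i$ have the same law. The densities of $\xi$ and $\eta$ thus have the same average over coordinate sign changes. Since exponentials of distinct quadratic forms are linearly independent, there are signs $\epsilon_i$, possibly depending on $u$, with
$$\langle\Gamma u_i,u_j\rangle=\epsilon_i\epsilon_j\langle\Sigma u_i,u_j\rangle\quad\forall i,j\in S_0 .$$
For fixed signs, these equations define an algebraic subset of $E$. Finitely many such subsets cover almost all of $E$, so one of them is $E$. This gives $\Gamma_E=D\Sigma_ED$.
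\end{proof}

For the Gaussian correlation inequality, the condition says that the $E_i$ are pairwise orthogonal, in agreement with \cite{NT2}.

\subsection{From determinants to probabilities and volumes}

\begin{proof}[Proof of Corollary \ref{cor:schur}]
Oppenheim's inequality \cite[Section 7.8]{HJ} states that the entrywise product of positive semi-definite matrices satisfies $\det(A\circ B)\ge\det A\cdot\prod_kB_{kk}$. Let $E$ be split, and choose an orthonormal basis $(u_k)$ of $E$ with $u_k\in\R^{n_{i(k)}}$. In this basis, $\Sigma_E=\Gamma_E\circ B$, where $B=(R_{i(k)i(l)})_{k,l}$ is positive semi-definite with unit diagonal. Hence $\det\Gamma_E\le\det\Sigma_E$, and \eqref{eq:degenerate} applies.
\end{proof}

\begin{remark}
Exchanging the two measures gives a sharp reverse correlation inequality. If $\Gamma>0$ has diagonal blocks $\Gamma_{ii}$, then
$$\prod_{i=1}^I\gamma_{\Gamma_{ii}}(K_i)\le\gamma_\Gamma(K)\le\Big[\frac{\prod_i\det\Gamma_{ii}}{\det\Gamma}\Big]^{1/2}\prod_{i=1}^I\gamma_{\Gamma_{ii}}(K_i)\quad\forall K\in\K.$$
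Indeed, $\frac12\log\big(\prod_i\det\Gamma_{E_i}/\det\Gamma_E\big)$ is the relative entropy of the law of $P_EY$ with respect to the product of the laws of the $P_{E_i}Y$. Relative entropy decreases under projections, so it is largest for $E=\R^n$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:polytope}]
Let $U$ be the $n\times d$ matrix with rows $u_i$, and let $Q_U$ be the corresponding polytope. The matrix $\Pi_U=U(U^TU)^{-1}U^T$ is the covariance of $UZ$ for $Z\sim\gamma_{(U^TU)^{-1}}$. Therefore
\begin{equation}\label{eq:volume}
\gamma_{\Pi_U}([-\epsilon,\epsilon]^n)=\P(Z\in\epsilon Q_U)\sim\epsilon^d(2\pi)^{-d/2}\det(U^TU)^{1/2}|Q_U|\quad\text{as }\epsilon\downarrow0.
\end{equation}
For $\Lambda=\mathrm{diag}(\lambda_1,\cdots,\lambda_n)$, the Cauchy-Binet formula gives
$$\det(U^TU)\det(I_n+\Pi_U\Lambda)=\det\big(U^T(I_n+\Lambda)U\big)=\sum_{|B|=d}\big(\det(u_i)_{i\in B}\big)^2\prod_{i\in B}(1+\lambda_i).$$
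Comparing the coefficients of $\prod_{j\in J}\lambda_j$, we obtain
$$\det(U^TU)\det(\Pi_U)_J=\sum_{B\supset J,\ |B|=d}\big(\det(u_i)_{i\in B}\big)^2.$$
The same formulas hold for the matrix $V$ with rows $v_i$. So Theorem \ref{thm:box} applies to $\Sigma=\Pi_U$ and $\Gamma=\Pi_V$ with $C^2=\det(U^TU)/\det(V^TV)$. By \eqref{eq:volume}, $|Q_U|\le|Q_V|$.
\end{proof}

\section{From symmetric to non-symmetric}

\subsection{From the point of view of means}
The rotation sends two copies with mean $\alpha$ to one centered copy and one copy with mean $\sqrt2\alpha$. Theorem \ref{thm:main} handles the first. Iterating on the second, we reach a regime where only the distances from the means to the set matter. The next lemma compares these distances.

\begin{lemma}\label{lem:distance}
In the setting of Theorem \ref{thm:means}, let $L\in\K$ have non-empty interior. Set $d_\Sigma=\min_{x\in L}|x-\alpha|_\Sigma$ and $d_\Gamma=\min_{y\in L}|y-\beta|_\Gamma$. Then $d_\Gamma^2-d_\Sigma^2\le\Delta$.
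\end{lemma}

\begin{proof}
Let $y\in L$ attain $d_\Gamma$, and put $\xi=\Gamma^{-1}(\beta-y)$. Then $\langle\xi,x-y\rangle\le0$ for all $x\in L$. Varying one block of $x$ and using $L_i=-L_i$, we get
$$|\langle\xi_i,x_i\rangle|\le h_i:=\langle\xi_i,y_i\rangle\quad\forall x_i\in L_i .$$
If $\xi_i\ne0$, then $h_i>0$ and we set $A_i=\xi_i\xi_i^T/h_i$. Otherwise we set $A_i=0$. The matrix $A=\mathrm{diag}(A_1,\cdots,A_I)$ satisfies
$$Ay=\xi,\qquad\langle Ax,x\rangle\le\sum_ih_i=\langle Ay,y\rangle\quad\forall x\in L.$$
The first relation says that $y$ attains the minimum defining $q_\Gamma(A,\beta)$, so $q_\Gamma(A,\beta)=d_\Gamma^2+\sum_ih_i$. The second gives $q_\Sigma(A,\alpha)\le d_\Sigma^2+\sum_ih_i$. Subtracting proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:means}]
As $\Delta$ is homogeneous of degree two in $(\alpha,\beta)$, we may take $s=1$. Sets with empty interior are null, and by monotone convergence it suffices to treat bounded $K$. Fix $r>0$ and write $C=C(\Sigma,\Gamma)$. For $k\ge0$, let $\K_k$ consist of the sets in $\K$ which have non-empty interior and lie in the centered ball of radius $2^{k/2}r$. Define
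$$M_k=\sup_{K\in\K_k}\frac{\gamma_\Sigma(K-2^{k/2}\alpha)}{\gamma_\Gamma(K-2^{k/2}\beta)} .$$

We start with a rough bound, in which the constants $c_j>0$ depend only on $\Sigma,\Gamma,\beta,r$. Let $N=2^k$ and $K=\sqrt NL$ with $L\in\K_0$. Let $d_\Sigma,d_\Gamma$ and $y$ be as in Lemma \ref{lem:distance} and its proof. Then
$$\gamma_\Sigma(K-\sqrt N\alpha)\le c_1|K|e^{-Nd_\Sigma^2/2}.$$
The set $L'=y+\frac1N(L-y)$ is contained in $L$ and has volume $N^{-n}|L|$. Its points $z$ satisfy $|z-\beta|_\Gamma^2\le d_\Gamma^2+c_2/N$. Integrating only over $\sqrt NL'$ gives
$$\gamma_\Gamma(K-\sqrt N\beta)\ge c_3N^{-n}|K|e^{-Nd_\Gamma^2/2}.$$
By Lemma \ref{lem:distance},
\begin{equation}\label{eq:rough}
\log M_k\le2^k\Delta/2+c_4(k+1).
\end{equation}

Next, let $K\in\K_k$, and put $\alpha'=2^{(k+1)/2}\alpha$ and $\beta'=2^{(k+1)/2}\beta$. By (b) and (c), every slice of $K$ either is null or belongs to $\K_{k+1}$. Using Theorem \ref{thm:main} and then the definition of $M_{k+1}$,
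\begin{align*}
\gamma_\Sigma(K-2^{k/2}\alpha)^2&=\P(X'\in K^{X+\alpha'})\le C\,\P(Y'\in K^{X+\alpha'})=C\,\P(X+\alpha'\in K^{Y'})\\
&\le CM_{k+1}\,\P(Y+\beta'\in K^{Y'})=CM_{k+1}\,\gamma_\Gamma(K-2^{k/2}\beta)^2 .
\end{align*}
Thus $(M_k/C)^2\le M_{k+1}/C$, and so $\log(M_0/C)\le2^{-k}\log(M_k/C)$ for all $k$. Letting $k\to\infty$ and using \eqref{eq:rough}, we obtain $M_0\le Ce^{\Delta/2}$. As $r$ is arbitrary, \eqref{eq:means} follows.

Conversely, assume \eqref{eq:means} with constants $C',\Delta'$. Taking $s=0$ gives $C'\ge C$. For block diagonal $A\ge0$, the function $e^{-\langle Ax,x\rangle/2}$ is a mixture of indicators of sets in $\K$, by the layer cake formula in each block. Integrating \eqref{eq:means} over this mixture yields
$$\frac{e^{-s^2q_\Sigma(A,\alpha)/2}}{\sqrt{\det(I_n+\Sigma A)}}\le C'e^{s^2\Delta'/2}\frac{e^{-s^2q_\Gamma(A,\beta)/2}}{\sqrt{\det(I_n+\Gamma A)}} .$$
Letting $s\to\infty$ and taking the supremum over $A$ gives $\Delta'\ge\Delta$.
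\end{proof}

\subsection{From the point of view of barycenters}
We now allow non-symmetric factors and write $b_{K,\Sigma}=\gamma_\Sigma(K)^{-1}\int_Kx\,d\gamma_\Sigma(x)$.

\begin{proposition}\label{prop:counter}
For $\R^4=\R^2\oplus\R^2$, there exist $\Sigma,\Gamma>0$ and a product $K$ of two convex bodies such that $C(\Sigma,\Gamma)=1$ and $b_{K,\Sigma}=b_{K,\Gamma}=0$, but $\gamma_\Sigma(K)>\gamma_\Gamma(K)$.
\end{proposition}

\begin{proof}
Let $T$ be an equilateral triangle centered at the origin, let $K=T\times T$, and for $0<\rho<1$ set
$$\Sigma=\begin{pmatrix}I_2&\rho I_2\\ \rho I_2&I_2\end{pmatrix},\qquad\Gamma=\begin{pmatrix}I_2&-\rho I_2\\ -\rho I_2&I_2\end{pmatrix}.$$
These matrices are conjugate by $I_2\oplus(-I_2)$, which preserves every split subspace. So $C(\Sigma,\Gamma)=1$. Both barycenters vanish, by invariance under the simultaneous rotation of both planes by $2\pi/3$. As $\rho\to1$, we have $\gamma_\Sigma(K)\to\gamma_2(T)$, whereas $\gamma_\Gamma(K)\to\gamma_2(T\cap(-T))<\gamma_2(T)$.
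\end{proof}

For general convex sets, $\log C(\Sigma,\Gamma)$ can be replaced by the corresponding length of a path. The barycentric correction is the one in \cite[Section 4]{Ammari}.

\begin{theorem}\label{thm:bary}
Let $(\Sigma_\tau)_{\tau\in[0,1]}$ be a piecewise $C^1$ path in $\Sym_{>0}(n)$ from $\Sigma$ to $\Gamma$, and set
$$m(\tau)=\frac12\max_{E\text{ split}}\frac{d}{d\tau}\log\det(\Sigma_\tau)_E .$$
Let $K=K_1\times\cdots\times K_I$ be any product of closed convex sets with non-empty interior, and let $b=b_{K,\Sigma}$. Then
$$e^{|b|_\Sigma^2/2}\gamma_\Sigma(K)\le\exp\Big(\int_0^1m(\tau)\,d\tau\Big)\,e^{|b|_\Gamma^2/2}\gamma_\Gamma(K).$$
\end{theorem}

\begin{proof}
Fix a time $\tau$ near which the path is $C^1$, and put $\sigma(z)=\partial_\tau\log\varphi_{\Sigma_\tau}(z)$. This function is a constant plus a quadratic form in $z$. The split subspaces form a compact set, so $\log C(\Sigma_\tau,\Sigma_{\tau+h})=h\,m(\tau)+o(h)$ as $h\downarrow0$. Differentiating \eqref{eq:main} gives, for every $L\in\K$ with non-empty interior,
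\begin{equation}\label{eq:infinitesimal}
\frac1{\gamma_{\Sigma_\tau}(L)}\int_L\sigma\,d\gamma_{\Sigma_\tau}=\frac d{d\tau}\log\gamma_{\Sigma_\tau}(L)\ge-m(\tau).
\end{equation}

We keep the barycenter fixed along the path by an exponential tilt, as is done in \cite{LSX} for the Lebesgue measure. Define
\begin{equation}\label{eq:tilt}
\Psi(\tau)=\min_{\xi\in\R^n}\int_{K-b}e^{\langle\xi,z\rangle}\,d\gamma_{\Sigma_\tau}(z)=e^{|b|_{\Sigma_\tau}^2/2}\min_{\eta\in\R^n}\int_Ke^{\langle\eta,x-b\rangle}\,d\gamma_{\Sigma_\tau}(x),
\end{equation}
where the two expressions are related by $\eta=\xi+\Sigma_\tau^{-1}b$. Since $b\in\mathrm{int}(K)$, the first integral is coercive in $\xi$, with positive definite Hessian. Its minimizer is therefore unique and piecewise $C^1$ in $\tau$. Let $Z,Z'$ be independent, with law proportional to $e^{\langle\xi,z\rangle}\gamma_{\Sigma_\tau}$ on $K-b$ for this minimizer. Then
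$$\E Z=0,\qquad(\log\Psi)'(\tau)=\E\sigma(Z).$$

Set $U=(Z+Z')/\sqrt2$ and $V=(Z-Z')/\sqrt2$. As $\E Z=0$, the vectors $V$ and $Z$ have the same second moments, so $\E\sigma(Z)=\E\sigma(V)$. The density of $(U,V)$ is proportional to
$$\mathbf 1_{(K-b)^x}(y)\,e^{\sqrt2\langle\xi,x\rangle}\varphi_{\Sigma_\tau}(x)\varphi_{\Sigma_\tau}(y).$$
Given $U=x$, the law of $V$ is thus $\gamma_{\Sigma_\tau}$ conditioned on $(K-b)^x$, which belongs to $\K$ by (b). Hence \eqref{eq:infinitesimal} gives $(\log\Psi)'(\tau)\ge-m(\tau)$.

It remains to integrate in $\tau$. At $\tau=0$, the second minimum in \eqref{eq:tilt} is attained at $\eta=0$, so $\Psi(0)=e^{|b|_\Sigma^2/2}\gamma_\Sigma(K)$. At $\tau=1$, the choice $\eta=0$ gives $\Psi(1)\le e^{|b|_\Gamma^2/2}\gamma_\Gamma(K)$.
\end{proof}

\begin{remark}
Let $\Sigma$ be the block diagonal part of $\Gamma$, and let $\Sigma_\tau=(1-\tau)\Sigma+\tau\Gamma$. For split $E$, the function $\tau\mapsto\log\det(\Sigma_\tau)_E$ is concave with zero derivative at $0$, so $m\equiv0$. The same is true along any path that decreases in the order of quadratic forms. Concatenating such paths, and letting all blocks become equal to one Gaussian vector, recovers the correlation inequalities for centered sets \cite{NT2} and for sets with a common barycenter \cite[Theorem 4.4]{Ammari}.
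\end{remark}

\end{document}
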